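# Orbit closures and Ellis semigroups of self-similar tiling flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Ω be the self-similar tiling flow of a primitive aperiodic substitution, on any alphabet, with inflation factor λ. When λ is not a Pisot number we prove a rigidity theorem for Ω×Ω: a pair of tilings either has a dense orbit or overlaps in only finitely many ways. Consequently Ω is topologically mixing, has finitely many topological factors, and is a finite-to-one extension of a canonical doubly minimal flow. We use this to decide when the Ellis semigroup of Ω is a complete conjugacy invariant among all minimal flows. The number of minimal flows sharing that semigroup is finite if λ is not Pisot, and at least the continuum if λ is Pisot.

## 1. Introduction

The Ellis semigroup $E(X)$ of a flow on a compact Hausdorff space $X$ is the closure of its time-$t$ maps in $X^X$. An *Ellis morphism* $E(X)\to E(Y)$ is a continuous map sending the time-$t$ map to the time-$t$ map for every $t$. If it exists, it is unique and multiplicative. We write $E(X)\cong E(Y)$ if it is bijective. Kellendonk and Yassawi [KY26] ask when an Ellis morphism is induced by a factor map, and when $E(X)$ determines $X$.

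Let σ be a primitive aperiodic substitution with Perron eigenvalue λ. Give each letter $a$ a length $\ell_a>0$ such that $\sigma(a)$ has total length $\lambda\ell_a$. Translation acts on the resulting space Ω of tilings of ℝ. We call Ω a *self-similar flow*. It is weakly mixing exactly when λ is not a Pisot number [So07]. Integers count as Pisot numbers, and Salem numbers do not.

**Theorem A.** *Suppose λ is not Pisot. There is a factor map $\pi:\Omega\to\Omega_0$, with fibres of bounded finite size, such that:*

1. *The orbit of $(x,y)$ is dense in $\Omega^2$ unless $\pi y=\pi x+s$ for some $s\in\mathbb R$. In the latter case the tiles of $x$ and $y$ overlap in only finitely many ways, up to translation.*
2. *Every proper closed invariant subset of $\Omega^2$ lies in $\{(x,y):\pi y=\pi x+s\text{ for some }|s|\le C\}$, for some $C$.*
3. *Ω is topologically mixing.*
4. *Ω has only finitely many closed invariant equivalence relations, and π factors through every non-trivial factor of Ω.*

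We call $\Omega_0$ the *core* of Ω, and we call Ω *reduced* if π is injective. By (1) the core is *doubly minimal*: any two points on different orbits form a pair with dense orbit. By (4) it is *prime*: every factor map from it onto a non-trivial flow is a conjugacy.

**Theorem B.** *Suppose λ is not Pisot. Let $\mathcal L$ be a minimal left ideal of $E(\Omega)$ and let $e\in\mathcal L$ be an idempotent.*

1. *$\mathcal L$ is conjugate to a self-similar flow whose inflation factor is a power of λ. The structure group $e\mathcal L$ is isomorphic to $\mathbb R\times G$ with $G$ finite.*
2. *The minimal flows $Y$ admitting an Ellis morphism $E(\Omega)\to E(Y)$ are exactly the finitely many factors $\mathcal L/Q$. Each non-trivial one is a finite-to-one extension of $\Omega_0$.*
3. *$E(\mathcal L/Q)\cong E(\Omega)$ if and only if $\bigcap_{g\in G}Qg$ is the diagonal. The semigroup $E(\Omega)$ determines Ω among all minimal flows if and only if the diagonal is the only such $Q$.*
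4. *$E(\Omega_0)$ determines $\Omega_0$ among all minimal flows. If Ω′ is a reduced non-Pisot self-similar flow, every Ellis morphism $E(\Omega)\to E(\Omega')$ is induced by a factor map.*

**Theorem C.** *For a self-similar flow Ω, the number of conjugacy classes of minimal flows $Y$ with $E(Y)\cong E(\Omega)$ is finite if λ is not Pisot, and at least $2^{\aleph_0}$ if λ is Pisot. The second conclusion also holds for every minimal subshift whose maximal equicontinuous factor is infinite.*

Section 8 gives non-Pisot examples where the number is one and where it is larger.

### Previous results

Kellendonk and Yassawi [KY26] give sufficient conditions, imposed on both systems, for an Ellis morphism to come from a factor map. Their conditions concern the singular fibres over the maximal equicontinuous factor. In their examples, and in the computations of [KY22], that factor is infinite. Theorem B treats weakly mixing flows, where it is trivial, and assumes nothing about $Y$ beyond minimality.

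Kenyon, Sadun and Solomyak [KSS] characterised topological mixing for substitutions on two letters with second eigenvalue of modulus different from 1. They allow arbitrary tile lengths, and their theorem gives A(3) for two letters. Their proof uses planar lattice geometry. Theorem A(3) shows that weak mixing and topological mixing are equivalent for self-similar flows on every alphabet, including the Salem case.

Cortez, Durand and Petite [CDP] proved that a linearly repetitive Delone system has finitely many aperiodic Delone factors. Theorem A(4) concerns all topological factors.

Rigidity of products goes back to Ratner's work on horocycle flows [R]. Doubly minimal systems were constructed by King [K] and Weiss [W]. For substitution flows, measure-theoretic minimal self-joinings are known in particular examples of Chacon type [Son]. To my knowledge, no classification of orbit closures in $\Omega^2$ was known for general non-Pisot substitutions, even on two letters.

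Theorems A and B use the self-similar tile lengths. They make no claim about other lengths or about the underlying subshift.

### Method

Section 3 shows that the pair $(x,x+s)$ has many kinds of overlaps when $s$ is large. Section 4 deduces that the pairs with boundedly many kinds at all scales form a closed equivalence relation $R$. Section 5 shows by a sumset argument that every closed set invariant under translation and inflation meets $R$. Section 6 shows that an orbit which follows $R$ on a half-line and then leaves it is dense, and deduces Theorem A.

Overlaps come from Solomyak [So97]. Sections 5 and 6 follow the general plan of Furstenberg's ×2, ×3 theorem [F]. The ideas of adding up near-coincidences and of selecting scales are taken from [FHOR] and [Hoc]. Lemma 5 adapts the known finiteness of asymptotic composants [BD].

## 2. Overlaps

Rescale time so that all $\ell_a$ lie in $\mathbb Q(\lambda)\cap(0,1]$. Two tilings *agree* on an open interval $I$ if they have the same labelled tiles meeting $I$. We have $x_j\to x$ when $x_j$ agrees with $x+\varepsilon_j$ on $(-L_j,L_j)$, for some $\varepsilon_j\to0$ and $L_j\to\infty$.

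Let ω be the inflation map, which expands by λ and subdivides. Then $\omega(x+t)=\omega x+\lambda t$. If $x,y$ agree on $I$, then $\omega x,\omega y$ agree on $\lambda I$. We use the following standard facts [So97, So98].

* There are finitely many patches of any bounded length, up to translation.
* Ω is minimal, has no periodic orbit, and has a unique invariant probability measure μ. This measure is ω-invariant.
* *Linear repetitivity:* for some $C$, every patch of length $r\ge1$ occurs in every window of length $Cr$.
* *Recognisability:* ω is a homeomorphism, and there is ρ such that $x,y$ agree on $(-1,1)$ whenever $\omega x,\omega y$ agree on $(-\rho,\rho)$.

Translation and inflation act diagonally on pairs $z=(x,y)\in\Omega^2$. "Invariant" means translation invariant. Define the *shear*
$$z^s=(x,y+s),\qquad Z^s=\{z^s:z\in Z\}.$$
Shears commute with translations, and $\omega(z^s)=(\omega z)^{\lambda s}$. The diagonal is denoted Δ.

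An *overlap* of $z=(x,y)$ is a pair of tiles $P\in x$, $P'\in y$ whose interiors meet. We regard it as occupying the intersection of those interiors. Its *offset* is the left endpoint of $P'$ minus that of $P$, and lies in $(-1,1)$. Its *type* consists of the two labels and the offset.

Let $O(z)$ be the set of types occurring in $z$, and let $O(z,I)$ be the set of types of overlaps meeting $I$. Put $n(z)=|O(z)|$. Call $z$ *commensurable* if $n(z)<\infty$. The following properties are elementary.

**(O1)** If $z_j\to z$, each overlap of $z$ is a limit of overlaps of $z_j$. Hence $\{z:n(z)\le K\}$ is closed, and so is $\{z:O(z)\subset\mathcal F\}$ for any finite set $\mathcal F$.

**(O2)** If $z$ has an overlap of a given type starting or ending at 0, there are finitely many possibilities for $z$ on $(-L,L)$.

**(O3)** $|O((x,x''),I)|\le |O((x,x'),I)|\cdot|O((x',x''),I)|$. To see this, choose a tile of $x'$ meeting a given overlap of $(x,x'')$ inside $I$. The types of its overlaps with the two given tiles determine the given type.

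**(O4)** Each type in $O(z)$ produces a finite set of types in $O(\omega z)$, depending only on that type, and all of $O(\omega z)$ arises in this way. Commensurability is preserved by ω and by shears. By (O2) and recognisability it is also preserved by $\omega^{-1}$.

**(O5)** For each $L$ there is a finite set $\mathcal W_L\subset\Omega^2$ with the following property. If $z$ has an overlap with offset $t$, then a translate of $z$ agrees on $(-L,L)$ with $w^t$ for some $w\in\mathcal W_L$. Indeed, translate so that $P$ starts at 0. Then both $x$ and $y-t$ have a vertex at 0, so each has finitely many possible restrictions to $(-L-1,L+1)$.

**In Sections 3–6, λ is not Pisot.**

## 3. Large shears have many overlaps

Put $N(s)=n(x,x+s)$. This is finite, independent of $x$, and even in $s$.

**Proposition 1.** *$N(s)\to\infty$ as $|s|\to\infty$.*

*Proof.* Choose an embedding $\tau:\mathbb Q(\lambda)\to\mathbb C$ such that $\beta=\tau(\lambda)$ satisfies $\beta\neq\lambda$ and $|\beta|\ge1$. By Perron–Frobenius, $|\beta|<\lambda$.

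Let $h(x)=\tau(\ell_a)/\ell_a$, where $a$ labels the tile of $x$ at the origin. On $L^2(\mu)$ define unitary operators $U_sf(x)=f(x-s)$ and $Wf=f\circ\omega$. They satisfy $U_sW=WU_{\lambda s}$. Set
$$b(s)=\int_0^sU_uh\,du .$$
The integral of $u\mapsto h(x-u)$ between two vertices $p<q$ of $x$ is $\tau(q-p)$. Over a level-$k$ supertile it is $\beta^k\tau(\ell_a)$, so $h$ has mean zero.

*Step 1: reduction to $L^2$.* We have $b(s)(x-u)=\tau(q-p)+O(1)$, where $p,q$ are the left endpoints of the tiles containing $u$ and $u+s$. The number $q-s-p$ is an offset of $(x,x-s)$. So the continuous function $u\mapsto b(s)(x-u)$ stays within a bounded distance of a set of at most $N(s)$ points. Its range is connected, and therefore has diameter $O(N(s))$. Its mean is zero, so $\|b(s)\|_\infty=O(N(s))$. It remains to prove that $\|b(s)\|_2\to\infty$.

*Step 2: renormalisation.* The function $\lambda Wh-\beta h$ integrates to zero over each tile. Integrating it from the left endpoint of the current tile gives a bounded function $g$ with
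$$Wb(\lambda s)-\beta b(s)=U_sg-g. \tag{1}$$
The function $g$ depends only on the tile at the origin and its position. Subtract a constant so that $g$ has mean zero.

By Perron–Frobenius, the integrals of $g$ over level-$k$ supertiles are $O(\lambda^{(1-\delta)k})$ for some $\delta\in(0,1)$. Cutting an interval into boundedly many supertiles of each level gives
$$\Big\|\frac1T\int_0^TU_ug\,du\Big\|_\infty=O(T^{-\delta}). \tag{2}$$

Write $U_s=\int e^{2\pi is\xi}\,d\Pi(\xi)$. Let $\Pi_j$ be the spectral projection onto $S_j=\{\lambda^{-j-1}<|\xi|\le\lambda^{-j}\}$. Then $\Pi_jW=W\Pi_{j+1}$. Taking $T=\lambda^j/2$ in (2) gives $\|\Pi_jg\|=O(\lambda^{-\delta j})$ for $j\ge0$. Put
$$v_j=\int_{S_j}\frac{d\Pi(\xi)\,h}{2\pi i\xi},\qquad\text{so that}\qquad \Pi_jb(s)=(U_s-1)v_j .$$
Applying $\Pi_j$ to (1) shows that $Wv_{j+1}-\beta v_j-\Pi_jg$ is fixed by every $U_s$. It lies in the range of $\Pi_j$, so it is zero. The vectors $w_j=\beta^{-j}W^jv_j$ lie in the range of $\Pi_0$ and satisfy
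$$w_{j+1}-w_j=\beta^{-j-1}W^j\Pi_jg .$$
Hence they converge as $j\to+\infty$ to some $w$, and $|\beta|^j\|w_j-w\|=O(\lambda^{-\delta j})$.

*Step 3: $w\ne0$.* Suppose $w=0$. Then $\|v_j\|=O(\lambda^{-\delta j})$ for $j\ge0$. Also $\|v_j\|=O(\lambda^j)$ for $j<0$. So $v=\sum_j v_j$ lies in $L^2$, and $b(s)=U_sv-v$.

We now use the return-word argument of Host [Hos]. Choose a patch containing two tiles with the same label, at distance $u>0$. Then $u\in\mathbb Q(\lambda)$. Let $A$ be the set of tilings whose origin lies in the middle third of the first of these tiles, in an occurrence of that patch. Put $A_k=\omega^kA$, so that $\mu(A_k)=\mu(A)>0$.

For $x\in A_k$, the tilings $x$ and $x-\lambda^ku$ agree on $(-c\lambda^k,c\lambda^k)$ for a fixed $c>0$. Therefore $\|1_{A_k}(U_{\lambda^ku}f-f)\|\to0$ for continuous $f$, and by density for all $f\in L^2$. But on $A_k$,
$$U_{\lambda^ku}v-v=b(\lambda^ku)=\beta^k\tau(u).$$
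This is a contradiction, since $|\beta|\ge1$ and $\tau(u)\ne0$.

*Step 4.* Since $v_j=\beta^jW^{-j}w_j$ and $|\beta|\geq 1$,
$$\|b(s)\|^2\ge\sum_{j\ge0}\|(U_{\lambda^{-j}s}-1)w_j\|^2 .$$
Suppose the left side stays bounded along a sequence $s\to\infty$. Write $s=\lambda^kt'$ with $t'\in[1,\lambda)$, and pass to a subsequence on which $t'\to t$. Putting $j=k-i$ and applying Fatou's lemma gives
$$\sum_{i\ge0}\|(U_{\lambda^it}-1)w\|^2<\infty .$$
The spectral measure of $w$ is non-zero and carried by $S_0$. So there is $\xi\ne0$ with $\sum_i\operatorname{dist}(\lambda^it\xi,\mathbb Z)^2<\infty$. By Pisot's theorem [Sa, Ch. I], this forces λ to be a Pisot number, a contradiction. ∎

**Lemma 2.** *There is $C_0\ge1$ with the following property. Suppose $z$ and $z'$ agree on $(-1,1)$ with $w^t$ and $w^{t'}$ respectively, where $w\in\Omega^2$ and $|t-t'|\le1/C_0$. If $\lambda^k\ge C_0$, then*
$$n(\omega^kz)\,n(\omega^kz')\ge N(\lambda^k(t'-t)).$$

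*Proof.* By linear repetitivity, choose $C_0$ so that every type of $(y,y+s)$ occurs in every interval of length $C_0(|s|+1)$. Put $(x,y)=\omega^k(w^t)$, $s=\lambda^k(t'-t)$ and $I=(-\lambda^k,\lambda^k)$. Then $|I|\ge C_0(|s|+1)$. Apply (O3) to the three tilings $y$, $x$, $y+s$. ∎

## 4. The relation R and its exit pairs

Define
$$R=\{z\in\Omega^2:\ \sup_{k\ge0}n(\omega^kz)<\infty\}.$$
By (O3) and (O4), this is an invariant equivalence relation and $\omega R=R$. Call a type *good* if it occurs in some pair in $R$, and *bad* otherwise. A pair is *good on $I$* if all its overlaps meeting $I$ are good.

**Lemma 3.**

(a) *There are finitely many good types. A pair lies in $R$ if and only if it is good on ℝ. In particular $R$ is closed.*

(b) *For each $L$ there is $L'$ such that a pair which is good on $(-L',L')$ agrees on $(-L,L)$ with a pair in $R$.*

(c) *The $R$-classes have bounded finite size, and the sets $R^s$, $s\in\mathbb R$, are pairwise disjoint.*

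*Proof.* (a) Suppose there are infinitely many good types. By (O5) we find $z,z'\in R$ as in Lemma 2 with $t\ne t'$. As $k\to\infty$, the left side in Lemma 2 stays bounded and the right side tends to infinity. This is a contradiction.

If $z$ is good on ℝ, then so is every $\omega^kz$, by (O4). Hence $z\in R$. Closedness follows from (O1).

(b) Otherwise there are counterexamples $z_j$ that are good on $(-j,j)$. Translate each by at most 1 so that an overlap starts at 0. By (O2), along a subsequence they all agree on $(-L-1,L+1)$. A limit point agrees with them there and lies in $R$, a contradiction.

(c) By (a), there is $M$ such that the members of any one class have at most $M$ restrictions to $(-1,1)$. Since ω permutes the classes, the same bound holds on $(-\lambda^k,\lambda^k)$ for every $k$. So classes have at most $M$ members.

If $(x,y)$ and $(x,y+s)$ both lie in $R$, then so does $(y,y+s)$. Thus $N(\lambda^ks)$ is bounded, and $s=0$. ∎

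Let $\pi:\Omega\to\Omega_0=\Omega/R$ be the quotient map. Then $R^s=\{(x,y):\pi y=\pi x+s\}$, and every pair in $R^s$ is commensurable.

**Lemma 4.** *If $z$ is commensurable, every limit point of $(\omega^{-k}z)_{k\ge0}$ lies in $R$.*

*Proof.* By (O1) it suffices to show that $n(\omega^{-k}z)$ is bounded. Sort the types of $\omega^{-k}z$ into boundedly many classes, according to their labels, a pair $w\in\mathcal W_1$ given by (O5), and an interval of length $1/C_0$ containing the offset.

Take offsets $t,t'$ from one class, with $k$ large, and put $s=\lambda^k(t'-t)$. Lemma 2 gives $N(s)\le n(z)^2$. So $|s|\le S$, where $S$ does not depend on $k$.

Two translates of $z=(x,y)$ agree on $(-\lambda^k,\lambda^k)$ with $v=\omega^k(w^t)$ and with $v^s$ respectively. Choose vertices $p,q\in[0,1]$ of the first and second tilings of $v$. Then $q-p$ and $q+s-p$ are both differences between a vertex of $y$ and a vertex of $x$, and both have modulus at most $S+1$. There are finitely many such differences, because $z$ is commensurable. Hence $s$ lies in a finite set independent of $k$, and the classes have bounded size. ∎

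An *exit pair* is a pair outside $R$ that is good on a half-line. We will use the following observation and its mirror image.

**(E)** *Suppose $z_j$ is good on $(-L_j,0)$, where $L_j\to\infty$, and has a bad overlap starting at 0. Then every limit point of $(z_j)$ is an exit pair.*

Indeed, the limit is good on $(-\infty,0)$ by (O1). By (O2) the $z_j$ have finitely many restrictions to $(-1,1)$, so the bad overlap persists in the limit.

**Lemma 5.** *There is a finite set $\mathcal E$ of exit pairs, permuted by ω, such that every exit pair is a translate of a member of $\mathcal E$.*

*Proof.* By symmetry it suffices to treat exit pairs $z$ that are good on a left half-line. Let $p(z)$ be the point where the first bad overlap starts. By (O4), $\omega z$ is again such a pair, and $p(\omega z)\ge\lambda p(z)$. By recognisability and Lemma 3(b) with $L=\rho$, so is $\omega^{-1}z$, and $p(\omega^{-1}z)\ge(p(z)-L')/\lambda$. Thus
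$$0\le p(\omega z)-\lambda p(z)\le L'.$$
So $\lambda^{-k}p(\omega^kz)$ increases to a limit $p^*(z)\in[p(z),p(z)+C]$, where $C=L'/(\lambda-1)$. It satisfies $p^*(z+t)=p^*(z)+t$ and $p^*(\omega z)=\lambda p^*(z)$.

Each $p(\omega^kz)$ is determined by $p(z)$ and the restriction of $z$ to $(p(z)-1,p(z)+C+1)$. Hence so is $p^*(z)$. The overlap ending at $p(z)$ is good. By (O2), the pairs with $p^*=0$ therefore have finitely many restrictions to $(-1,1)$, say $M$. Since ω permutes these pairs, they have at most $M$ restrictions to $(-\lambda^k,\lambda^k)$ for every $k$. So there are at most $M$ of them. ∎

For Sections 5 and 6, replace ω and λ by a power so that **ω fixes every member of $\mathcal E$**. This does not change Ω or $R$, and Lemmas 3 and 4 remain valid. A commensurable pair fixed by ω lies in $R$. Hence no exit pair is commensurable.

## 5. Inflation-invariant sets

**Proposition 6.** *Every non-empty closed invariant set $Z\subset\Omega^2$ with $\omega Z\subset Z$ meets $R$.*

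*Proof.* Replacing $Z$ by $\bigcap_{k\geq 0}\omega^kZ$, assume $\omega Z=Z$. By Lemma 4 it suffices to find a commensurable pair in $Z$. Suppose there is none.

Let $d$ be the degree of a number field containing the tile lengths, and put $\gamma=1/d$. A set of reals is *η-separated* if its points are at mutual distance at least η.

*Step 1: every $z\in Z$ has an η-separated set of at least $c\eta^{-\gamma}$ offsets, for all $0<\eta<1$.* Here $c>0$ does not depend on $z$ or η.

The offsets of consecutive overlaps differ by one of the numbers $-\ell_a$, $\ell_b$, $\ell_b-\ell_a$. With these steps as edges, the offsets of $z$ form an infinite connected graph. It has a connected subgraph with $K$ vertices for every $K$.

A non-zero difference θ of two of those vertices is a signed sum of fewer than $K$ steps. So all conjugates of θ are $O(K)$, and a fixed integer multiple of θ is an algebraic integer. The norm of a non-zero algebraic integer has modulus at least 1. Hence $|\theta|\ge c'K^{-d}$, which proves Step 1.

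Call a finite set $B\subset\mathbb R$ a *cluster* if there is a pair $z$ with $z^b\in Z$ for all $b\in B$. Translates of clusters are clusters, and so are their multiples by $\lambda^{\pm1}$.

*Step 2: for all integers $r\ge0$ and $k\ge1$ there are $\lambda^{-k}$-separated sets $B_1,\dots,B_r\subset[0,1]$, each containing 0, such that*
$$B_1+\dots+B_r\ \text{ is a cluster}\qquad\text{and}\qquad\prod_{i=1}^r|B_i|\ge\lambda^{\gamma rk}.$$

We use induction on $r$. For $r=0$ the sum is $\{0\}$. Assume the statement for $r$ and all $k$. Fix $k$, let $m$ be large, and apply the hypothesis with $mk$ in place of $k$. We obtain sets $B_1,\dots,B_r$ and a pair $z$ with $z^b\in Z$ for all $b\in\sum_i B_i\subset[0,r]$. In particular $z\in Z$.

Apply Step 1 to $z$, and then (O5) with $L=r+1$. This gives a pair $w$ and a $\lambda^{-mk}$-separated set $B_{r+1}\subset(-1,1)$, with $|B_{r+1}|\ge c_r\lambda^{\gamma mk}$, such that for every $t\in B_{r+1}$ the pair $w^t$ agrees on $(-r-1,r+1)$ with a translate of $z$. Consequently
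$$w^b\text{ agrees on }(-1,1)\text{ with a point of }Z,\quad\text{for every }b\in B_1+\dots+B_{r+1}. \tag{3}$$

We now choose a scale at which to magnify. For $0\le j<m$, let $M_{ij}$ be the largest size of a $\lambda^{-(j+1)k}$-separated subset of $B_i$ of diameter less than $\lambda^{-jk}$. Then $1\le M_{ij}\le\lambda^k+1$.

Greedy covering shows that the part of $B_i$ in a half-open interval of length $\lambda^{-jk}$ is covered by at most $M_{ij}$ half-open intervals of length $\lambda^{-(j+1)k}$. Hence $|B_i|\le2\prod_jM_{ij}$, and so
$$\prod_{j=0}^{m-1}\ \prod_{i=1}^{r+1}M_{ij}\ \ge\ c_r'\,\lambda^{\gamma(r+1)mk}.$$
The indices $j<\sqrt m$ contribute a factor $e^{O(\sqrt m)}$. So there is $j=j(m)\ge\sqrt m$ with
$$\prod_{i=1}^{r+1}M_{ij}\ge(1-o(1))\,\lambda^{\gamma(r+1)k}\qquad(m\to\infty). \tag{4}$$

Choose subsets $B_i'\subset B_i$ realising $M_{ij}$, and let $b_i=\min B_i'$. Put
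$$D_i=\lambda^{jk}(B_i'-b_i),\qquad w_m=\omega^{jk}\big(w^{\,b_1+\dots+b_{r+1}}\big).$$
Each $D_i\subset[0,1]$ is $\lambda^{-k}$-separated and contains 0. By (3), for every $b\in\sum_i D_i$ the pair $w_m^b$ agrees on $(-\lambda^{jk},\lambda^{jk})$ with a point of $Z$.

Let $m\to\infty$ along a subsequence on which $w_m$ converges and each $D_i$ has constant size and converges. The windows exhaust ℝ and $Z$ is closed, so the sum of the limit sets is a cluster. By (4), the product of their sizes is at least $\lambda^{\gamma(r+1)k}$. This completes the induction.

*Step 3.* Take $k=1$ in Step 2. Each $B_i$ has at most $\lambda+1$ points. So the number of indices $i$ with $|B_i|\ge2$ tends to infinity with $r$. Each such $B_i$ contains 0 and a point of $[1/\lambda,1]$. Taking partial sums of these points, we get clusters that are 1-dense in arbitrarily long intervals.

Multiply by negative powers of λ and translate. For each $q\geq 1$ this gives a cluster that is $1/q$-dense in $[-q,q]$. By compactness there is a pair $(x,y)$ with $(x,y+t)\in Z$ for all real $t$. By minimality $(x,x)\in Z$. This pair is commensurable, a contradiction. ∎

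## 6. Proof of Theorem A

**Lemma 7.** *Let $Z\subset\Omega^2$ be closed and invariant, and suppose $z_j\in Z$ converge to a point of $R^s$. Then either $f^s\in Z$ for some $f\in\mathcal E$, or $z_j\in R^{s_j}$ for all large $j$, with $s_j\to s$.*

*Proof.* There are $s_j\to s$ and $L_j\to\infty$ such that $z_j^{-s_j}$ is good on $(-L_j,L_j)$. Suppose infinitely many of these pairs lie outside $R$. Translate each so that a finite endpoint of its maximal good interval around 0 moves to the origin. By (E), a limit point $f$ is an exit pair, and $f^s\in Z$. Translate $f$ into $\mathcal E$. ∎

**Proposition 8.** *Every exit pair has a dense orbit in $\Omega^2$.*

*Proof.* Among the finitely many orbit closures of members of $\mathcal E$, let $K$ be one that is minimal under inclusion. It suffices to show $K=\Omega^2$. Say $K$ is the orbit closure of $f\in\mathcal E$. Then $\omega K=K$, and $f$ has infinitely many offsets.

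*We first show that $K$ meets $R^s$ for some $s\ne0$.* Let $Z_j$ be the set of $z\in K$ such that $z^\varepsilon$ agrees on $(-j,j)$ with a point of $K$, for some $0<|\varepsilon|<1/j$. By (O5), $Z_j$ is non-empty. The decreasing intersection $\bigcap_j\overline{Z_j}$ is non-empty, closed and invariant, and ω maps it into itself. By Proposition 6 it meets $R$.

So there are $z_j\in Z_j$ converging to a point of $R$. Let $\varepsilon_j\neq 0$ be the associated shears. For large $j$, the pair $z_j$ agrees on $(-2,2)$ with $r_j^{\delta_j}$, where $r_j\in R$ and $\delta_j\to0$. Both $r_j^{\delta_j}$ and $r_j^{\delta_j+\varepsilon_j}$ then agree on $(-1,1)$ with points of $K$.

At least one of $\delta_j$ and $\delta_j+\varepsilon_j$ is non-zero; call it $\eta_j$. Choose $k_j\to\infty$ with $\lambda^{k_j}|\eta_j|\in[1,\lambda]$. Applying $\omega^{k_j}$ and passing to a limit gives a point of $K\cap R^s$ with $1\le|s|\le\lambda$.

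*We now show $K=\Omega^2$.* The point just found is a limit of translates of $f$. None of these lies in any $R^{s'}$, because $f$ is not commensurable. By Lemma 7, $K\supset K_1^s$, where $K_1$ is the orbit closure of some member of $\mathcal E$.

Applying $\omega^{-k}$ gives $K\supset K_1^{s/\lambda^k}$ for every $k$. Letting $k\to\infty$ gives $K\supset K_1$, so $K_1=K$ by the choice of $K$. Thus the shears by $s/\lambda^k$ map $K$ into itself. By iteration and closedness, so does the shear by $ts$ for every $t\ge0$. Half-orbits are dense in Ω, so $K$ contains some $\{x\}\times\Omega$. By invariance, $K=\Omega^2$. ∎

**Proposition 9.** *Every minimal set $J\subset\Omega^2$ lies in some $R^s$.*

*Proof.* It suffices to show that $J$ meets some $R^s$. Take $(x,y)\in J$. By recurrence there are $t_j\to\infty$ and $\varepsilon_j\to0$ such that each of the pairs
$$(x,\ x+t_j),\qquad (y,\ y+t_j+\varepsilon_j)$$
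consists of two tilings agreeing on $(-j,j)$. Both pairs are good on that interval. The first is not in $R$, by Lemma 3(c). By repetitivity it has a bad overlap to the right of 0.

Move to the origin the first positive point at which a bad overlap starts in either pair, and pass to a limit. We obtain $(x',y'),(x'',y'')\in J$ such that $(x',x'')$ and $(y',y'')$ are both good on $(-\infty,0)$. Each of these two pairs is in $R$ or is an exit pair. By (E), at least one is an exit pair.

*Suppose both are exit pairs.* Then $x'$ and $y'$ are translates of tilings fixed by ω. Some shear $J^s$ therefore contains a pair fixed by ω. Being minimal, $J^s$ is ω-invariant. It meets $R$ by Proposition 6.

*Suppose only one is.* By symmetry, say $(x',x'')$ is an exit pair and $\pi y'=\pi y''$. Let $J_0=(\mathrm{id}\times\pi)J$, a minimal subset of $\Omega\times\Omega_0$. The orbit of $(x',x'')$ is dense by Proposition 8. So for any $x_1,x_2\in\Omega$ there is $v\in\Omega_0$ with $(x_1,v),(x_2,v)\in J_0$.

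Taking $x_2=x_1+t$, we see that $J_0$ meets its image under translation of the first coordinate by $t$. Both sets are minimal, so they are equal. This holds for every $t$, so $J_0=\Omega\times\Omega_0$. In particular $(x,\pi x)\in J_0$, which means that $J$ meets $R$. ∎

*Proof of Theorem A.* The fibres of π have bounded size by Lemma 3(c).

(2) Let $Z\ne\Omega^2$ be closed and invariant. By Proposition 8 it contains no shear of an exit pair. So the second alternative of Lemma 7 always holds in $Z$. By Proposition 9, the orbit of any $z\in Z$ accumulates on some $R^s$. Hence $z\in R^{s(z)}$ for a unique number $s(z)$. Lemma 7 also shows that $z\mapsto s(z)$ is continuous on $Z$. It is therefore bounded.

(1) Apply (2) to the orbit closure. Pairs in $R^s$ are commensurable.

(3) Suppose $U,V\subset\Omega$ are non-empty open sets and $(U+t_j)\cap V=\emptyset$ with $|t_j|\to\infty$. The closure of $\bigcup_j\Delta^{t_j}$ is invariant and misses $U\times V$. It meets every $R^{t_j}$, which contradicts (2).

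(4) Let $Q\ne\Omega^2$ be a closed invariant equivalence relation, and suppose it meets $R^s$. By minimality, $Q\cap R^s$ projects onto Ω. So there is a chain $x_0,x_1,\dots$ with $(x_i,x_{i+1})\in Q\cap R^s$. Then $(x_0,x_k)\in Q\cap R^{ks}$ for all $k$, and (2) forces $s=0$. Hence $Q\subset R$.

It remains to show that $R$ has finitely many closed invariant subsets $Z$. Let $\mathcal P_k(Z)$ be the set of restrictions to $(-2,2)$ of those pairs in $\omega^{-k}Z$ that have an overlap starting at 0. By (O2), all the $\mathcal P_k(Z)$ are subsets of one finite set $\mathcal P$. If $\mathcal P_k(Z)=\mathcal P_k(Z')$, then $Z$ and $Z'$ have the same restrictions to $(-\lambda^k,\lambda^k)$. So distinct sets $Z$ have distinct $\mathcal P_k(Z)$ for all large $k$. There are therefore at most $2^{|\mathcal P|}$ of them. ∎

## 7. The Ellis semigroup

We use the following standard facts [A]. A minimal left ideal $\mathcal L$ of $E(X)$ is a minimal flow. If $e\in\mathcal L$ is idempotent, then $pe=p$ for all $p\in\mathcal L$, the set $e\mathcal L$ is a group, and any tuple of points fixed by $e$ has minimal orbit closure. Factor maps induce Ellis morphisms.

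If $J$ is a subflow of a power of $X$, the coordinatewise action gives an Ellis morphism $E(X)\to E(J)$. When $X$ is minimal, a coordinate projection induces its inverse. Thus, for minimal $X$,
$$E(J)\cong E(X)\quad\text{for every non-empty subflow }J\text{ of a power of }X. \tag{5}$$
In particular $E(\mathcal L)\cong E(X)$.

*Proof of Theorem B.* (1) Fix $x\in e\Omega$, and let $F$ be the finite set of points of $e\Omega$ that are $R$-related to $x$. For $y\in e\Omega$, the pair $(x,y)$ has minimal orbit closure. By Proposition 9,
$$e\Omega=\bigsqcup_{s\in\mathbb R}(F+s).$$
Each $p=pe\in\mathcal L$ commutes with translations, so it is determined by its restriction to $F$. Hence $p\mapsto(py)_{y\in F}$ embeds $\mathcal L$ in the set $R^{(F)}\subset\Omega^F$ of tuples whose coordinates are pairwise $R$-related.

Superimpose the tilings of such a tuple. Label each interval between consecutive vertices by the tuple of tiles covering it, up to translation. By Lemma 3(a) there are finitely many labels. The argument at the end of Section 6 shows that $R^{(F)}$ has finitely many closed invariant subsets. Hence $\omega^k\mathcal L=\mathcal L$ for some $k\ge1$.

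The map $\omega^k$ subdivides each expanded interval according to its label alone. This defines a substitution on the labels occurring in $\mathcal L$, with inflation factor $\lambda^k$. Since $\mathcal L$ is minimal, the substitution is primitive and its tiling space is $\mathcal L$. It is aperiodic because $\mathcal L$ factors onto Ω. The number $\lambda^k$ is not Pisot, since it has the conjugate $\beta^k$ with $1\le|\beta^k|<\lambda^k$.

Each $g\in e\mathcal L$ permutes $e\Omega$ and preserves $R$. So $gF=F+s(g)$ for a unique real number $s(g)$. The map $s$ is a homomorphism, and its kernel $G$ embeds in the permutation group of $F$. The elements $y\mapsto ey+t$ form a central subgroup that $s$ maps bijectively onto ℝ. Hence $e\mathcal L\cong\mathbb R\times G$.

(2) Given an Ellis morphism $\Phi:E(\Omega)\to E(Y)$ and a point $y\in Y$, the map $p\mapsto\Phi(p)y$ is a factor map $\mathcal L\to Y$. The converse follows from (5).

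By (1), Theorem A applies to $\mathcal L$. So $\mathcal L$ has finitely many factors, and each non-trivial one is a finite-to-one extension of its core $\mathcal L_0$. In particular $\Omega_0$ factors onto $\mathcal L_0$. Since $\Omega_0$ is prime, the two cores are conjugate.

(3) Let $\Phi:E(\Omega)\to E(\mathcal L/Q)$ be the Ellis morphism, and let $p,q\in\mathcal L$. Then $\Phi(p)=\Phi(q)$ exactly when $(pl,ql)\in Q$ for all $l\in\mathcal L$. We have $pl=p(el)$ and $el\in\mathbb R\times G$. Since $Q$ is invariant, the condition says that $(pg,qg)\in Q$ for all $g\in G$. So Φ is injective on $\mathcal L$ exactly when $\bigcap_gQg$ is the diagonal.

In that case $\mathcal L$ embeds in $E(\mathcal L/Q)$, which is a subflow of a power of $\mathcal L/Q$. By (5), $E(\mathcal L/Q)\cong E(\mathcal L)\cong E(\Omega)$. This proves the first assertion.

If the diagonal is the only such $Q$, then every minimal $Y$ with $E(Y)\cong E(\Omega)$ is conjugate to $\mathcal L$, and this includes Ω. If there is another such $Q$, then $\mathcal L/Q$ has fewer closed invariant equivalence relations than $\mathcal L$. These two flows are then not conjugate, and both have Ellis semigroup $E(\Omega)$.

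(4) By double minimality, the points of $\Omega_0$ fixed by a minimal idempotent form a single orbit. As in (1), a minimal left ideal of $E(\Omega_0)$ is therefore conjugate to $\Omega_0$. As in (2), a minimal $Y$ with $E(Y)\cong E(\Omega_0)$ is a non-trivial factor of $\Omega_0$. It is conjugate to $\Omega_0$ by primality.

Finally, suppose Ω′ is reduced and there is an Ellis morphism $E(\Omega)\to E(\Omega')$. By (2), Ω′ factors onto $\Omega_0$. Since Ω′ is prime, it is conjugate to $\Omega_0$, and so is a factor of Ω. By uniqueness, this factor map induces the given morphism. ∎

*Proof of Theorem C.* The non-Pisot case follows from Theorem B(2).

Let $X$ be a Pisot self-similar flow, or a minimal subshift with infinite maximal equicontinuous factor. Let $\chi:X\to H$ be the maximal equicontinuous factor map. Here $H$ is a compact metrisable abelian group. Let $H_0$ be the orbit of its identity.

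The subgroup $H_0$ is proper. For a subshift this holds because $H_0$ is countable. For a Pisot flow, the group of continuous eigenvalues contains $\alpha\mathbb Z[\lambda^{-1}]$ for some $\alpha\ne0$ [So07, §5], so $H$ is not a single closed orbit. A proper dense σ-compact subgroup is meagre. By Mycielski's theorem [Ke, 19.1], $H_0$ has $2^{\aleph_0}$ cosets.

For each $\kappa\in H$ choose a minimal set
$$J_\kappa\subset\{(x,y)\in X^2:\chi(y)-\chi(x)=\kappa\}.$$
By (5), $E(J_\kappa)\cong E(X)$.

Fix a minimal metrisable system $Y$. Two points of $X$ whose orbits stay sufficiently close for all time are translates of each other. So two sufficiently close factor maps $Y\to X$ differ by a translation. Since $C(Y,X)$ is separable, there are only countably many factor maps $Y\to X$ up to translation.

If $J_\kappa$ is conjugate to $Y$, then $J_\kappa=\{(\varphi y,\psi y):y\in Y\}$ for two such maps. Translating φ or ψ does not change the coset $\kappa+H_0$. So each conjugacy class accounts for only countably many cosets, and the $J_\kappa$ fall into $2^{\aleph_0}$ classes. ∎

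## 8. Examples

Call a tiling *asymptotic* if it agrees on a half-line with a different tiling of Ω.

**Proposition 10.** *A non-Pisot self-similar flow is reduced if and only if no two distinct asymptotic tilings are $R$-related.*

*Proof.* Necessity is clear. Assume the condition, and let $J\subset R$ be minimal. By superposition, $J$ is a suspension of an infinite subshift. So it contains distinct points $(x,y)$ and $(x',y')$ that agree on a half-line.

If $x=x'$, then $y,y'$ violate the condition. So $x\ne x'$, and likewise $y\ne y'$. Then $x$ and $y$ are asymptotic and $R$-related, so $x=y$. Thus $J=\Delta$.

Now suppose $z\in R\setminus\Delta$. Its orbit accumulates on Δ. Since $R$ has finitely many offsets, the two tilings of $z$ agree on arbitrarily long intervals. Centre at finite endpoints of maximal such intervals and pass to a limit. As in (E), we obtain distinct $R$-related tilings that agree on a half-line. This contradicts the condition. ∎

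**A flow determined by its Ellis semigroup.** Let
$$\sigma(a)=aabaa,\qquad\sigma(b)=bbbabbb.$$
Then $\lambda=5+\sqrt2$, and we may take $\ell_a=1$ and $\ell_b=1+\sqrt2$. The conjugate of λ is $\beta=5-\sqrt2>1$.

For each letter $c$, the word $\sigma(c)$ begins and ends with $c$. By recognisability, the point where two asymptotic tilings separate is therefore a supertile vertex at every level. So every asymptotic tiling is a translate of one of the four fixed points $\sigma^\infty(c).\sigma^\infty(c')$.

Give $a$ and $b$ the conjugate weights $1$ and $1-\sqrt2$. The substitution multiplies weights by β. Each prefix of $\sigma(c)$ has weight between 0 and the weight of $\sigma(c)$. By induction the same holds for $\sigma^k(c)$.

Let $x$ and $y$ be fixed points with right halves $\sigma^\infty(a)$ and $\sigma^\infty(b)$. In the notation of Section 3,
$$b(\lambda^k)(x)-b(\lambda^k)(y)\ge\beta^k.$$
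This difference equals $-\tau(t)+O(1)$ for an offset $t$ of $(x,y)$. So $(x,y)$ is not commensurable. The same argument applies to left halves, since both words $\sigma(c)$ are palindromes.

Thus translates of distinct fixed points are never $R$-related. Distinct translates of one fixed point are not $R$-related either, by Lemma 3(c). By Proposition 10, Ω is reduced. It is therefore doubly minimal and prime, and any minimal flow with the same Ellis semigroup is conjugate to it.

**Finite ambiguity occurs.** For the same σ, define a morphism $q$ from words to $S_3$ by $q(a)=(12)$ and $q(b)=(23)$. Then $q\circ\sigma$ is $q$ followed by conjugation by a 3-cycle, so $q\circ\sigma^3=q$.

Following [KY26, §5.3], decorate successive letters $c_i$ with elements $g_i\in S_3$ satisfying $g_{i+1}=g_iq(c_i)$. Then $\sigma^3$ lifts to a substitution on decorated letters. The image of $(a,g)$ begins with
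$$(a,g)\,(a,gq(a))\,(b,g)\,(a,gq(b)),$$
and the image of $(b,g)$ contains a decorated $a$. So the lift is primitive.

Let $\widetilde\Omega$ be its self-similar flow. The group $S_3$ acts freely on it by left multiplication of the decorations. Put $Y=\widetilde\Omega/\langle(12)\rangle$. The conjugates of $\langle(12)\rangle$ intersect trivially, so $\widetilde\Omega$ embeds in a power of $Y$. By (5), $E(\widetilde\Omega)\cong E(Y)$. By Theorem A(4), $Y$ has fewer closed invariant equivalence relations than $\widetilde\Omega$, so the two flows are not conjugate.
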